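\documentclass[amsmath,amssymb]{revtex4}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\avg}[1]{\langle{#1}\rangle}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\stm}[2]{\par\medskip\noindent\textbf{#1.} \textit{#2}\par\medskip}
\newcommand{\pf}{\noindent\textit{Proof.} }
\newcommand{\done}{\hfill$\square$\par\medskip}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}
\title{On the universal flexibility of incoherent linear systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The flexibility of a system with bounded degrees of freedom and linear constraints is measured by the volume of its set of solutions. For $N$ variables in an interval and $\alpha N$ exact equations, we determine rigorously the exponential rate of this volume and the value $\alpha_c$ at which the solutions disappear. One replica symmetric formula holds for all dense matrices with i.i.d.\ subgaussian entries. It also holds without disorder: it gives the volume of every central section of the cube whose projector has nearly constant diagonal and off-diagonal entries that tend to zero, however slowly. With random inhomogeneities and random orientations of the variables, both the volume and the threshold extend to deterministic matrices of Hadamard and Paley type.
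\end{abstract}
\maketitle

A cell or a market has to respect many balance conditions, and it can respond to its environment only through the freedom that these conditions leave. Often the conditions are linear and the variables are bounded. The stationary fluxes of a metabolic network solve one mass balance equation for each metabolite, and each flux has a finite range \cite{fba}. In the efficient phase of the Minority Game, the frequencies with which the agents use their strategies cancel the excess demand in every state of the market \cite{MG}. In both examples the admissible states form an affine section of a cube, and one wants to know how large this section is.

Computing the volume of a polytope is $\#P$-hard \cite{DF}, and the general bounds for sections of the cube \cite{Vaaler,Ball} differ by an exponential factor when the number $M$ of equations is proportional to the number $N$ of variables. More is known for uniformly random central sections. Their mean volume was found in \cite{KL}, and their fluctuations in fixed codimension were studied in \cite{APS}.

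Bianconi and Mulet \cite{BM} approached dense random systems with the replica method. They described a transition between a satisfiable and an unsatisfiable phase, and proposed an expression for the volume based on an ansatz in which a fraction of the variables is free. For Gaussian coefficients such thresholds are now understood \cite{Wendel,TOH}. Moreover, a parametrization of the kernel turns the Gaussian problem into a Gardner problem \cite{Gardner,ST}. When the walls of the cube are replaced by a smooth potential, its free energy is known if the saddle point is unique \cite{BCPS}, and for Lipschitz potentials without this assumption \cite{CCM}.

Real constraints, however, are not Gaussian. It has long been expected that suitable deterministic matrices behave like rotation invariant ones \cite{MPR}. This has been proved for iterative algorithms \cite{DLS,WZF,GJKP} and for regularized regression \cite{DSL}, when the relevant off-diagonal entries are at most $N^{-1/2+o(1)}$. For the related transition in sparse recovery see \cite{BP}. The closest work to ours is that of Fan, Misiakiewicz, Wang and Wen \cite{FMWW}, who used Langevin dynamics to carry this universality over to free energies. Their theorem concerns bounded couplings and requires a condition of high temperature type. Exact equations correspond instead to zero temperature.

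In this paper we solve the problem with exact equations and hard walls, in the whole satisfiable phase. We do so for the ensemble of \cite{BM}, whose expression for the volume we correct, and for deterministic matrices. For central sections we need no rate of decay of the matrix elements at all. Three ingredients are new: a bound on diagrams by pairs of spanning trees, a coupling proof that the saddle point is unique, and a rounding argument which turns approximate solutions of a deterministic system into exact ones.

We consider the system
\be
\sum_{i=1}^N\xi_i^\mu s_i=g^\mu\quad(\mu=1,\dots,M),\qquad s_i\in\omega=[a,b],
\label{system}
\ee
with $M/N\to\alpha\in(0,1)$. We put $\theta=1-\alpha$, $n=N-M$, $L=b-a>0$, $x_0=(a+b)/2$ and $\Omega=\omega^N$. For small $t$ of either sign, $\omega_t=[a-t,b+t]$ and $\Omega_t=\omega_t^N$. The equations define an affine space $\cF$ of dimension $n$, parallel to a linear space $\cE$. Our object is the $n$-dimensional volume $V=V(\omega)$ of $\cF\cap\Omega$. The unnormalized volume of \cite{BM} is $\tilde V=\int_\Omega\delta(\xi s-g)\,ds=V/\sqrt{\det\xi\xi^T}$.

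The answer depends on $\alpha$, on $\omega$, and on a number $\gamma\ge0$ which measures the inhomogeneity. Let $z,z'$ be independent standard Gaussians. Let $\nu_y$ be the Gaussian law of mean $y$ and variance $v$ conditioned to $\omega$, and let $m(y)$ be its mean. With $y=\tau z$, the saddle point equations for $v>0$ and $\tau\ge0$ are
\be
\E\,\Var(\nu_y)=\alpha v,\qquad \E\,(m(y)-y)^2=\theta\tau^2-\gamma^2 .
\label{saddle}
\ee
At their solution we define the entropy
\be
\phi=\E\ln\Prob_{z'}(\tau z+\sqrt v\,z'\in\omega)+\frac\theta2\ln(2\pi v)+\frac{\theta\tau^2-\gamma^2}{2v}+\frac H2,
\qquad H=-\alpha\ln\alpha-\theta\ln\theta ,
\label{phi}
\ee
and we put $\phi=-\infty$ if there is no solution. The critical ratio is
\be
\alpha_c=1-\inf_{\tau>0}\frac{\E\,\dist(\tau z,\omega)^2+\gamma^2}{\tau^2}.
\label{alphac}
\ee
We write ``w.h.p.'' for ``with probability tending to one''. A sequence of systems with $\alpha\ne\alpha_c$ obeys the \emph{volume law} if $N^{-1}\ln V\to\phi$ in probability and if, for $\alpha>\alpha_c$, w.h.p.\ there is no solution at all. The last requirement is dropped when $\gamma=0$ and $0\in\omega$, since $s=0$ may then be a solution.

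\stm{Theorem 1}{Equations (\ref{saddle}) have exactly one solution for $\alpha<\alpha_c$ and none for $\alpha>\alpha_c$. Let the $\sqrt N\xi_i^\mu$ be independent copies of a subgaussian variable of mean zero and variance $\sigma^2>0$. Let $g$ be deterministic, with $|g|^2/M\to\sigma^2\gamma^2$ and $\max_\mu|g^\mu|=o(\sqrt N)$. Then (\ref{system}) obeys the volume law for every $\alpha\neq\alpha_c$.}

Now let $\xi$ be a deterministic matrix of rank $M$, and let $P$ be the orthogonal projector on its kernel. We call the sequence \emph{incoherent} if
\be
\frac1N\sum_i(P_{ii}-\theta)^2+\frac1N\sum_{i\ne j}P_{ij}^4\longrightarrow0 .
\label{incoh}
\ee
The second term tends to zero as soon as $\max_{i\ne j}|P_{ij}|\to0$. We call the sequence \emph{flat} if, in addition, there are constants $c_0,C_0>0$ such that $P_{ii}\ge c_0$ and $\sum_{j\ne i}P_{ij}^4\le C_0/N$ for every $i$. We study
\be
\sum_i\xi_i^\mu\epsilon_i(s_i-w_i)=0,\qquad s_i\in\omega ,
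\label{detsystem}
\ee
where the $\epsilon_i$ are uniform signs and the $w_i$ are centered Gaussians of variance $\rho^2=\gamma^2/\theta$, all independent. When the rows of $\xi$ are orthonormal, this means that the $g^\mu$ are independent Gaussians of variance $\rho^2$. The signs play no role if $x_0=0$, and if also $\gamma=0$ then $V$ is not random.

\stm{Theorem 2}{(a) For every incoherent sequence, the volume of $\ker\xi\cap[-L/2,L/2]^N$ satisfies
\be
\frac1N\ln V\to\theta\ln L+\frac H2+\Delta(\alpha),\qquad
\Delta(\alpha)=\max_{x>0}\Big[\ln\Prob(|z|\le x)-\theta\ln\big(x\sqrt{2/\pi}\big)\Big].
\label{central}
\ee
(b) For every flat sequence, every $\omega$ and every $\gamma$ with $\alpha\ne\alpha_c$, the system (\ref{detsystem}) obeys the volume law.}

We first show that a volume with soft walls is the same for all incoherent sequences. We then compute it, harden the walls, and finally return to independent entries. Until that last step we work with (\ref{detsystem}), so that $\cF=w+\cE$ and $\cE$ is the range of $\hat P=DPD$, with $D=\mathrm{diag}(\epsilon)$. For a uniformly random (Haar) projector of rank $n$ the left side of (\ref{incoh}) has mean $O(1/N)$, and what we prove for incoherent sequences applies to it as well. The letters $c,C$ denote positive constants independent of $N$.

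We start with the diagrams. Call a multigraph $\cG$, with loops allowed, Eulerian if it is connected and all its degrees are even. Put $t_\cG(A)=N^{-1}\sum\prod_{uv\in\cG}A_{i_ui_v}$, where the product runs over the edges and the sum over one index $i_u\in\{1,\dots,N\}$ for each vertex.

\stm{Lemma 1}{For Eulerian $\cG$ we have $|t_\cG(P)|\le1$. Along an incoherent sequence, $t_\cG(P)$ converges to a limit that depends only on $\cG$ and $\theta$.}

\pf Allow a different symmetric matrix $A_e$ of norm at most one on each edge. Follow an Euler circuit and give each visit to a vertex its own index. Identify the indices of successive visits to the same vertex by writing $\delta_{ij}=\E\zeta_i\zeta_j$, with a fresh vector $\zeta$ of random signs each time. This gives $Nt_\cG=\E\,\mathrm{tr}(D_1A_1D_2A_2\cdots)$ with diagonal sign matrices $D_l$. Hence
\be
|t_\cG|\le\min_e\|A_e\|_{\rm HS}/\sqrt N\le1 ,
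\label{euler}
\ee
a variant of the bound of \cite{MS}. In the same way, an Euler trail between two pendant ends defines a matrix of norm at most one.

Let $R$ be $P$ with its diagonal set to zero, so that $\|R\|\le1$ and $\sum_jR_{ij}^2\le1$. By (\ref{incoh}) and (\ref{euler}),
\be
t_\cG(R)=t_\cG(P-\theta)+o(1)=\sum_{F}(-\theta)^{|F|}\,t_{\cG/F}(P)+o(1),
\label{contract}
\ee
where $F$ runs over sets of edges and $\cG/F$ is the Eulerian graph obtained by contracting them. We use induction on the number of edges, starting from $t_\cG=1$ for a single vertex. A vertex of degree two without a loop can be suppressed, since $P^2=P$. If there is no such vertex, by (\ref{contract}) it suffices to prove $t_\cG(R)\to0$. This is trivial if $\cG$ has a loop, so assume that it has none and that all degrees are at least four.

Let $S$ be a minimal nonempty set of vertices with at most two outgoing edges; it may be the whole vertex set. Then $|S|\ge2$. Cuts are even, so every nonempty proper subset of $S$ has at least four outgoing edges. A partition of $S$ into $k\ge2$ parts is therefore crossed by at least $(4k-2)/2=2k-1$ edges inside $S$. By the theorem of Nash-Williams and Tutte \cite{NWT}, a graph in which each such partition is crossed by at least $2(k-1)$ edges has two edge-disjoint spanning trees. So $S$ carries two such trees $\cT_1,\cT_2$ and a further edge $e$.

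The part of $\cG$ outside $S$, if present, is an Euler trail, and for fixed indices in $S$ it contributes a factor of modulus at most one. The Cauchy--Schwarz inequality gives
\[
N|t_\cG(R)|\le\Big(\sum\prod_{\cT_1\cup e}R^2\Big)^{1/2}\Big(\sum\prod_{\cT_2}R^2\Big)^{1/2}.
\]
Summing over leaves one at a time bounds the second sum by $N$. In the first sum, take another edge $f$ of the cycle closed by $e$ and use $R_e^2R_f^2\le(R_e^4+R_f^4)/2$. Each of the two terms is now a sum over a tree, and is at most $\sum_{ij}R_{ij}^4=o(N)$. \done

We pass from diagrams to algorithms. Expansion in trees followed by polynomial approximation is the method of \cite{DLS,WZF}, and the conditioning of a Haar matrix used below is that of \cite{VAMP}.

\stm{Lemma 2}{Start from independent standard Gaussian vectors $W^0,\dots,W^k$. Build $X$ in a fixed number of steps, each of which either multiplies an earlier vector by $\hat P$ or applies a fixed Lipschitz function, coordinate by coordinate, to earlier vectors. Let $|f(x)-f(y)|\le C(1+|x|+|y|)|x-y|$. Then $N^{-1}\sum_if(X_i)$ converges in $L^1$ to a constant, which is the same for all incoherent sequences with the given $\theta$.}

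\pf Call \emph{polynomial vector} an expression built from the constant vector and the $W^l$ by linear combinations, coordinatewise products and multiplication by $\hat P$. The average $\bar Y=N^{-1}\sum_iY_i$ of such a vector is a linear combination of sums over labelled trees. Each edge carries an entry of $P$, and a vertex $u$ with label $i$ carries $\epsilon_i^{\deg u}$ times a monomial in the $W_i^l$.

Expand the expectation in joint cumulants of the vertex factors. A cumulant vanishes unless all its labels coincide and its total degree is even, and it does not depend on the common label. Hence $\E\bar Y$ is a fixed linear combination of Eulerian $t_\cG(P)$, and it has a universal limit $\mathsf L(Y)$. In the variance of $\bar Y$ only terms that join the two trees survive, so the variance is $O(1/N)$ for given $P$.

A \emph{Gaussian family} is a finite set of polynomial vectors whose joint moments under $\mathsf L$ are those of independent standard Gaussians. We claim that any finite set of polynomial vectors consists of coordinatewise polynomials in a Gaussian family. We begin with the $W^l$ and add members of the form $Z^j=(\hat P-\theta)U^j/\sqrt{\alpha\theta}$. Here $U^j$ is a polynomial in the earlier members, and $U^1,Z^1,\dots,U^j,Z^j$ are orthonormal for $\mathsf L$. Their span $\cS$ is invariant under $\hat P$. Suppose that a polynomial $Y$ in the current family is to be multiplied by $\hat P$. If $Y\in\cS$, nothing is needed. Otherwise let $U^{j+1}$ be the normalized component of $Y$ orthogonal to $\cS$. Then $\hat PY$ is a polynomial in the family enlarged by $Z^{j+1}$.

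Since $\mathsf L$ is universal, we may check that the enlarged family is Gaussian for a Haar projector. Given the earlier members, $\hat P$ is known on $\cS$ and is Haar on $\cS^\perp$. For $U\in\cS^\perp$ we then have $\hat PU=BU+\sqrt{B(1-B)}\,|U|\,e$, where $B\to\theta$ in probability and $e$ is a uniform unit vector orthogonal to $\cS$ and $U$. The projection of $U^{j+1}$ on $\cS$ has length $o(\sqrt N)$. So $Z^{j+1}$ is within $o(\sqrt N)$ of a standard Gaussian vector independent of the earlier members. The joint empirical law therefore has the required limit. All its moments are bounded, so they converge too. This proves the claim, including the orthonormality.

It follows that for every $\delta>0$ there is a polynomial vector $Y$, the same for all sequences, with $\limsup\E|X-Y|^2/N\le\delta$. Indeed, multiplication by $\hat P$ preserves this property. A Lipschitz function of polynomial vectors is a function of polynomial growth of a Gaussian family, and polynomials are dense in Gaussian $L^2$, so Lipschitz steps preserve it as well. Finally $N^{-1}\sum_if(Y_i)$ converges in $L^1$ to a Gaussian integral, and we let $\delta\to0$. \done

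We now soften the walls. Call a smooth function $u$ \emph{soft} if $-k_2\le u''\le-k_1<0$, and define
\be
Z(u)=\int_{\cF}\exp\sum_iu(s_i),
\ee
with Gibbs measure $\mu$ and Gibbs average $\avg{\cdot}$. As in \cite{FMWW}, we reach $\mu$ through the dynamics.

\stm{Lemma 3}{For soft $u$, $N^{-1}\ln Z(u)$ converges in $L^1$ to a constant $\varphi(u)$, which is the same for all incoherent sequences with the given $\theta$ and $\rho$.}

\pf The discretized Langevin dynamics on $\cF$ is
\be
X^0=w=\rho W^0,\qquad X^{k+1}=X^k+\hat P\big(h\,u'(X^k)+\sqrt{2h}\,W^{k+1}\big).
\label{langevin}
\ee
Fix $w$ and $\epsilon$. For $h\le2/(k_1+k_2)$, Theorem 1 of \cite{DK} bounds the quadratic Wasserstein distance between the law of $X^k$ and $\mu$ by $(1-k_1h)^k$ times the initial distance, plus $2(k_2/k_1)\sqrt{hn}$. The initial distance is at most $C(\sqrt N+|w|)$, because the mode $s^*$ of $\mu$ satisfies $k_1|s^*-w|\le|u'(w)|$ and $\avg{|s-s^*|^2}\le n/k_1$. So the distance is an arbitrarily small multiple of $\sqrt N+|w|$ for suitable $h$ and $k$ independent of $N$. By Lemma 2, $N^{-1}\sum_i\avg{f(s_i)}$ has a universal limit in $L^1$.

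Apply this to the potentials $tu-(1-t)s^2/2$, $0\le t\le1$, with $f=u+s^2/2$. The $t$-derivative of $\ln Z$ is $\sum_i\avg{f(s_i)}$, which is bounded by $C(N+|w|^2)$. At $t=0$ we have $Z=(2\pi)^{n/2}\exp(-|w-\hat Pw|^2/2)$. Integration over $t$ concludes the proof. \done

To evaluate $\varphi(u)$ we need a slightly more general saddle point. Let $u$ be soft, or let it be \emph{hard}, meaning that $e^u$ is the indicator of $\omega$. Define $\psi(y)=\ln\E\,e^{u(y+\sqrt vz')}$ and $\nu_y(s)\propto e^{u(s)-(s-y)^2/2v}$. This law has mean $m=y+v\psi'$ and variance $v+v^2\psi''\le v$. Put $y=w_0+\sqrt q\,z$, where $w_0$ is an independent centered Gaussian of variance $\rho^2$. For $\eta\ge0$ consider the equations
\be
-v\,\E\psi''(y)=\theta(1-2\eta v),\qquad v^2\,\E\psi'(y)^2=\theta q,\qquad v>0,\ q\ge0 ,
\label{general}
\ee
and the value
\be
\Phi(u,\eta)=\E\psi(y)+\frac\theta2\Big[\ln(2\pi v)+\frac qv\Big]-\theta\eta(q+v)+\frac H2 .
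\label{Phi}
\ee
For hard $u$ and $\eta=0$ these are (\ref{saddle}) and (\ref{phi}), with $\tau^2=\rho^2+q$.

\stm{Lemma 4}{Equations (\ref{general}) have at most one solution. They have one if $u$ is soft and $\eta>0$.}

\pf Take two solutions, indexed by $j=1,2$ and built on the same $w_0$ and $z$. Given $w_0$ and $z$, couple $s_j\sim\nu_{y_j}$ by the increasing map $s_2=S(s_1)$. Write $p_j=\psi_j'(y_j)$ and $\bar s_j=s_j-m_j$, so that $(s_j-y_j)/v_j=p_j+\bar s_j/v_j$. The first equation says that $\E\bar s_j^2=\alpha_jv_j$ with $\alpha_j=\alpha+2\eta\theta v_j$. Put $\Gamma=\E\bar s_1\bar s_2>0$ and $J(x)=x+1/x-2$.

Integrate by parts against $s_1-s_2$ under each of the two laws, and add the results:
\be
\E\big(u'(s_1)-u'(s_2)\big)(s_1-s_2)=\E(p_1-p_2)(m_1-m_2)+\Big[\E J(S')+\alpha_1+\alpha_2-\frac\Gamma{v_1}-\frac\Gamma{v_2}\Big].
\label{coupling}
\ee
In the hard case $u'=0$, and there are no boundary terms because $S$ fixes $a$ and $b$. The left side is nonpositive. We show that both terms on the right are nonnegative.

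Gaussian integration by parts, the Cauchy--Schwarz inequality and (\ref{general}) give
\[
\E\,p_j(m_l-w_0)=-\theta\sqrt{q_jq_l}\,(1/v_j-2\eta)+v_l\,\E p_jp_l\le2\eta\theta\sqrt{q_jq_l},
\]
with equality for $j=l$. So the first term is at least $2\eta\theta(\sqrt{q_1}-\sqrt{q_2})^2$.

For the second term, write $\nu=\nu_{y_1}$ and $\kappa(s)=\int_s^\infty(x-m_1)\nu(x)\,dx/(v_1\nu(s))\ge0$. For soft $u$ the function $(\ln\nu)'+(s-m_1)/v_1$ is nonincreasing and has mean zero. Its $\nu$-integral over $[s,\infty)$ is thus nonpositive, which says that $\kappa\le1$. The same bound follows for hard $u$ by approximation. Integration by parts gives $\E\kappa=\alpha_1$ and $\E\kappa S'=\Gamma/v_1$. Since $J$ is nonnegative and convex, $\E J(S')\ge\E\kappa J(S')\ge\alpha_1J(\Gamma/\alpha_1v_1)$. The bracket in (\ref{coupling}) is therefore at least
\[
\frac{\alpha_1^2v_1}\Gamma-\frac\Gamma{v_2}+\alpha_2-\alpha_1\ \ge\ (\alpha_1-\alpha_2)\Big(\sqrt{\frac{\alpha_1v_1}{\alpha_2v_2}}-1\Big)\ \ge\ 0 .
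\]
The first inequality uses $\Gamma^2\le\alpha_1v_1\alpha_2v_2$, and is strict unless $\bar s_1$ and $\bar s_2$ are proportional.

All terms of (\ref{coupling}) thus vanish. For soft $u$, strict concavity gives $s_1=s_2$. For hard $u$, the map $S$ is affine and fixes $a$ and $b$, so again $s_1=s_2$. Comparing the two densities gives $v_1=v_2$ and $q_1=q_2$.

For existence, consider
\[
f_1=-v\E\psi''-\theta(1-2\eta v),\qquad f_2=\E[\psi'\,(m-w_0)]-2\eta\theta q=q\E\psi''+v\E\psi'^2-2\eta\theta q .
\]
A common zero solves (\ref{general}). Since $0\le-\psi''\le k_2$, the function $f_1$ is negative for small $v$ and nonnegative at $v=1/2\eta$. Next, $f_2\ge0$ at $q=0$. As $\psi'=\int u'\,d\nu_y$ is within $k_2\sqrt v$ of $u'(m)$, we have
\[
\psi'\,(m-w_0)\le(|u'(w_0)|+k_2\sqrt v)\,|m-w_0|-k_1(m-w_0)^2 .
\]
The mean of the right side is bounded above uniformly in $q$, so $f_2<0$ for large $q$. The Poincar\'e--Miranda theorem gives a common zero. \done

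We can now use Theorem 3.1 of Barbier, Chen, Panchenko and S\'aenz \cite{BCPS}, which in our notation says the following. Let $G$ be an $N\times n$ matrix of independent centered Gaussians of variance $1/n$, and let $\eta>0$. Let $u\le0$ be concave, with bounded derivatives of orders two to four and $|u'|\le C(1+|u|^{1/2})$. If (\ref{general}) has a unique solution, then in $L^2$
\be
\frac1N\ln\int_{\mathbb R^n}\exp\Big[\sum_iu\big(w_i+(Gx)_i\big)-\eta|x|^2\Big]dx\ \longrightarrow\ \Phi(u,\eta)-\frac{H-\theta}2 .
\label{bcps}
\ee
The range of $G$ is a Haar subspace. The Jacobian of $x\mapsto w+Gx$ satisfies $N^{-1}\ln\sqrt{\det G^TG}\to(H-\theta)/2$, since the determinant is a product of rescaled $\chi^2$ variables. By Jensen's inequality, the term $\eta|x|^2$ lowers the left side of (\ref{bcps}) by at most $\eta\avg{|x|^2}/N$. For soft $u$ this is w.h.p.\ $O(\eta)$, because the singular values of $G$ stay away from zero. With Lemma 4 we conclude that $\varphi(u)=\lim_{\eta\to0}\Phi(u,\eta)$ for every soft $u$ that meets the above conditions.

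To harden the walls, fix a smooth convex $\chi\ge0$ that is symmetric about $x_0$, vanishes exactly on $\omega$, and has $\chi''=1$ outside a compact set. For $\lambda\ge2$ the potentials
\[
u_\lambda(s)=-\lambda\chi(s)-(s-x_0)^2/\lambda
\]
meet all the conditions. We shall use Vaaler's theorem \cite{Vaaler}, by which every central section of a cube of side one has volume at least one. It gives the second of the two bounds
\be
V\le e^{L^2N/\lambda}Z(u_\lambda),\qquad\qquad V\ge(2t)^n\ \text{ if $\cF$ meets $\Omega_{-t}$}.
\label{two}
\ee

\stm{Lemma 5}{We always have $\limsup_{\lambda\to\infty}\varphi(u_\lambda)\le\phi$. If $\alpha>\alpha_c$ then $\phi=-\infty$. If $\alpha<\alpha_c$ then $\phi$ is finite and $\varphi(u_\lambda)\to\phi$. As a function of $(a,b,\gamma)$ with values in $[-\infty,\infty)$, $\phi$ is continuous wherever $\alpha\ne\alpha_c$.}

\pf Consider any solution of (\ref{general}) and let $s\sim\nu_y$. The function $\psi(y)$ equals the entropy of $\nu_y$ plus the $\nu_y$-mean of $u(s)-(s-y)^2/2v-\frac12\ln2\pi v$. That entropy is at most $\frac12\ln2\pi ev$, and $\E(s-y)^2\ge\theta q$. Hence
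\[
\Phi(u,\eta)\le\E u(s)+\tfrac\theta2\ln v+C .
\]
We also have $\alpha v\le\E s^2$. Since $\E[y\,m(y)]=\tau^2\E m'(y)\ge\alpha\tau^2$, we have $\alpha^2\tau^2\le\E s^2$ as well. Finally $u\le C-cs^2$, uniformly for the $u_\lambda$ and for hard potentials with bounded endpoints. A lower bound on $\Phi$ therefore confines $(v,q)$ to a compact subset of $(0,\infty)\times[0,\infty)$.

On such a set we can pass to the limit in (\ref{general}) and (\ref{Phi}) by dominated convergence, using $-1/v\le\psi''\le0$. Choose $\eta_\lambda\to0$ with $|\Phi(u_\lambda,\eta_\lambda)-\varphi(u_\lambda)|\le1/\lambda$. Every finite limit point of $\varphi(u_\lambda)$ is then the value of a solution of (\ref{saddle}), and equals $\phi$ by uniqueness. The same holds for finite limit points of $\phi$ when $(a,b,\gamma)$ converges.

If (\ref{saddle}) has a solution, then $m(y)\in\omega$ gives $\E\,\dist(\tau z,\omega)^2+\gamma^2\le\theta\tau^2$. For $\tau>0$ this implies $\alpha\le\alpha_c$. For $\tau=0$ we get $\gamma=0$ and $m(0)=0$, so $0$ is interior to $\omega$ and $\alpha_c=1$. Thus $\phi=-\infty$ for $\alpha>\alpha_c$.

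It remains to bound $\varphi(u_\lambda)$ from below when $\alpha<\alpha_c$, uniformly in $\lambda$ and locally uniformly in $(a,b,\gamma)$. There are $t,q>0$ with $\E\,\dist(w_0+\sqrt qz,\omega_{-t})^2<\theta q$, and this persists for nearby parameters. Write
\[
\min_{|x|^2\le nq}\dist(w+Gx,\Omega_{-t})=\min_{|x|^2\le nq}\ \max_{|r|\le1}\Big[r\cdot(w+Gx)-\max_{s\in\Omega_{-t}}r\cdot s\Big].
\]
This is a convex-concave problem on compact convex sets. By the Gaussian min-max theorem \cite{TOH}, its upper tail is at most twice that of the problem in which $r\cdot Gx$ is replaced by $(|x|\,r\cdot\mathbf z+|r|\,\mathbf h\cdot x)/\sqrt n$, with independent standard Gaussian vectors $\mathbf z$ and $\mathbf h$. The choice $x=-\sqrt{nq}\,\mathbf h/|\mathbf h|$ bounds the latter problem by $[\dist(w+\sqrt q\,\mathbf z,\Omega_{-t})-\sqrt q|\mathbf h|]_+$, which vanishes w.h.p. So in the Haar case $\cF$ meets $\Omega_{-t}$ w.h.p., and (\ref{two}) gives $\varphi(u_\lambda)\ge\theta\ln2t-L^2/\lambda$. \done

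This proves the first sentence of Theorem 1. It also gives one half of the volume law for every incoherent sequence. By (\ref{two}) and Lemmas 3 and 5, $\limsup N^{-1}\ln V\le\phi$ in probability. Suppose next that $\alpha>\alpha_c$, and that $\gamma>0$ or $0\notin\omega$. With $l=1/\tau$, the ratio in (\ref{alphac}) is $\E\,\dist(z,l\omega)^2+l^2\gamma^2$. It diverges as $l\to\infty$, locally uniformly in $\omega$, so $\alpha_c$ is continuous in $\omega$. Hence $N^{-1}\ln V(\omega_t)\to-\infty$ for some $t>0$. A single solution in $\Omega$ would give $V(\omega_t)\ge(2t)^n$, so w.h.p.\ there is none.

We turn to the lower bound, for $\alpha<\alpha_c$. Here the difficulty is that a typical point of the soft measure has a positive fraction of its coordinates outside $\omega$. From now on $\mu$ is the Gibbs measure of $u_\lambda$, and constants do not depend on $\lambda$ or $\delta$ unless we say so. By Jensen's inequality,
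\[
\frac\lambda2\sum_i\avg{\chi(s_i)}\le\ln\int_\cF e^{-\sum_i\chi(s_i)}-\ln Z(u_\lambda)\le CN\quad\text{w.h.p.}
\]
So for any $\delta>0$ and all large $\lambda$, w.h.p.
\be
\avg{\dist(s,\Omega)^2}\le\delta^2N .
\label{close}
\ee
We use two more facts. First, since $u_\lambda\le0$, a set of $\mu$-measure at least $1/2$ has volume at least $Z(u_\lambda)/2$. Second, for fixed $t>0$ a ball of radius $C\delta\sqrt N$ is covered by $e^{\varepsilon(\delta)N}$ translates of $[-t,t]^N$, where $\varepsilon(\delta)\to0$ as $\delta\to0$. To see this, round each coordinate toward zero to a multiple of $t$, and count the integer vectors of $\ell_1$ norm at most $(C\delta/t)^2N$.

These facts already prove Theorem 2(a), where $\gamma=x_0=0$ and $\alpha_c=1$. By (\ref{close}), the points of $\cF$ within $2\delta\sqrt N$ of $\Omega$ have measure at least $1/2$. They are covered by $e^{\varepsilon(\delta)N}$ translates of $\Omega_t$. By Brunn's theorem the volume of parallel sections of a convex body is log-concave in the displacement, so the central section of a cube is the largest. Hence $V(\omega_t)\ge e^{-\varepsilon(\delta)N}Z(u_\lambda)/2$, and $\liminf N^{-1}\ln V(\omega_t)\ge\phi(\omega)$. Apply this to $\omega_{-t}$ and let $t\to0$, using Lemma 5. To identify $\phi$, note that the maximum in (\ref{central}) is attained. Its stationarity condition is the first equation of (\ref{saddle}) with $\tau=0$ and $v=(L/2x)^2$, and the second equation holds by symmetry. So (\ref{phi}) reduces to (\ref{central}).

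Without central symmetry we need the following \emph{rounding property}: for every $\delta>0$ and all large $\lambda$, w.h.p.
\be
\mu\big\{s:\ \dist(s,\cF\cap\Omega_{C\delta})\le C\delta\sqrt N\big\}\ge1/2 .
\label{round}
\ee
It implies the lower bound. Cover the ball of radius $C\delta\sqrt N$ in $\cE$ by cubes as above, and choose a point $e_j\in\cE$ in each cube that meets $\cE$. For $C\delta\le t$, the set in (\ref{round}) lies in the union of the sets $e_j+(\cF\cap\Omega_{3t})$. Thus $V(\omega_{3t})\ge e^{-\varepsilon(\delta)N}Z(u_\lambda)/2$, and we conclude as before.

For random matrices the rounding property comes from Kashin's inequality. If $\cE$ is the kernel of a matrix as in Theorem 1, and in particular if $\cE$ is Haar, there is a constant $K$ such that w.h.p.
\be
|r|\le K\|r\|_1/\sqrt N\qquad\text{for all }r\perp\cE .
\label{kashin}
\ee
Indeed $\|\xi\|\le C$ w.h.p. By \cite{RV}, any fixed set of at least $(1+\alpha)N/2$ columns forms a matrix with smallest singular value at least $c$, except with probability $e^{-cN}$. By a union bound this holds after the removal of any $c'N$ columns, for small $c'$. So $r=\xi^Ty$ keeps a fixed fraction of its length when its $c'N$ largest coordinates are removed, and what remains has length at most $\|r\|_1/\sqrt{c'N}$. By duality, (\ref{kashin}) says that
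\be
\text{for every $y\in\mathbb R^N$ there is $e\in\cE$ with }\|y-e\|_\infty\le K|y|/\sqrt N .
\label{dual}
\ee
Take for $y$ the difference between $s$ and its nearest point in $\Omega$. Then (\ref{close}) and (\ref{dual}) give (\ref{round}), and so the volume law holds in the Haar case.

Flat matrices need not satisfy (\ref{kashin}), since for those of Walsh--Hadamard type $\cE^\perp$ can contain vectors with $O(\sqrt N)$ nonzero entries. We therefore round only the vectors that actually occur. We use the iterated truncation of Lyubarskii and Vershynin \cite{LV}, with Gaussian concentration in place of their uncertainty principle.

\stm{Lemma 6}{Flat sequences have the rounding property when $\alpha<\alpha_c$ and $\gamma>0$.}

\pf Let $X$ be an iterate (\ref{langevin}) for $u_\lambda$ whose conditional law is w.h.p.\ within Wasserstein distance $\delta\sqrt N$ of $\mu$. Let $T_t(x)=\mathrm{sign}(x)(|x|-t)_+$ act on each coordinate. For thresholds $t_k$ to be chosen, define
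\[
y^0=T_{L/2}(X-x_0),\qquad r^k=(1-\hat P)y^k,\qquad y^{k+1}=T_{t_k}(r^k).
\]
Then $X-y^0\in\Omega$. By (\ref{close}) and Lemma 2, $|y^0|^2/N$ converges to a universal constant not larger than $4\delta^2$. Also $y^k-r^k\in\cE$ and $\|r^k-y^{k+1}\|_\infty\le t_k$, so for every $k$ there is $e\in\cE$ with
\be
\|y^0-e\|_\infty\le t_0+\dots+t_{k-1}+\|r^k\|_\infty .
\label{telescope}
\ee
It suffices to make the right side at most $C\delta$ w.h.p. Then $X-e\in\cF\cap\Omega_{C\delta}$ and $|e|\le C\delta\sqrt N$, and (\ref{round}) follows by coupling $X$ to $\mu$. We choose the thresholds in two stages.

The first stage has a bounded number of steps, so we may analyze it for a Haar projector. Let $r\perp\cE$ and $|r|\le t\sqrt N$, and put $A=\sum_i\min(r_i^2,t|r_i|)$. Then $|T_tr|^2\le|r|^2-A$. The Cauchy--Schwarz inequality gives $\|r\|_1^2\le A\sum_i\max(1,|r_i|/t)\le2NA$. With (\ref{kashin}) we obtain $|T_tr|\le c_1|r|$, where $c_1^2=1-1/(2K^2)$. Take $t_k=3\delta c_1^k$, so that $\sum_kt_k\le C\delta$. By induction $|r^k|\le t_k\sqrt N$ w.h.p. By Lemma 2, our flat sequence also has $\lim\E|r^k|^2/N\le t_k^2$ for each fixed $k$.

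To prepare the second stage, multiply $X-x_0$, $y^k$ and $r^k$ by $D$, keeping their names. Since $u_\lambda'(x_0+\cdot)$ and $T_t$ are odd, this replaces $\hat P$ by $P$, and the inputs become $D(w-x_0)$ and independent Gaussian vectors. Each $\epsilon_i(w_i-x_0)$ has the law of $\rho z+x_0\epsilon$, so it is an odd increasing function of a standard Gaussian. That function is asymptotically linear because $\rho>0$. It is Lipschitz, since its derivative is a ratio of two hazard rates which both grow linearly. Therefore all the $y^k$ and $r^k$ are odd, $\Lambda$-Lipschitz functions of one standard Gaussian vector. The constant $\Lambda$ depends on $\lambda$ and $\delta$, but not on $N$, on $k$ or on the thresholds.

Write $[r]_p=(N^{-1}\sum_i\E|r_i|^p)^{1/p}$. We use the Gaussian inequality $\|F-\E F\|_{L^p}\le C_p\|\,|\nabla F|\,\|_{L^p}$ \cite{Pisier}. Odd functions have mean zero, so it gives $[r^k]_{32}\le C\Lambda$. Interpolating with the bound on $[r^k]_2$, for any $d>0$ we find $k_0$ such that $[r^{k_0}]_{16}\le d$ for large $N$. For $k\ge k_0$ we change the thresholds to
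\[
t_k=\sqrt{d_k},\qquad d_k=d\,(1-c_0/2)^{k-k_0}.
\]

Suppose that $[r^k]_{16}\le d_k$. We have $r_i^{k+1}=(1-P_{ii})y_i^{k+1}-(Ry^{k+1})_i$, and the first term contributes at most $(1-c_0)d_k$ to $[r^{k+1}]_{16}$. Let $I^2=N^{-1}\sum_j\min\{1,(2|r_j^k|/t_k-1)_+\}^2$, which bounds the fraction of indices with $|r_j^k|>t_k$. By flatness and the Cauchy--Schwarz inequality,
\[
|\nabla(Ry^{k+1})_i|^2\le\Lambda^2\sum_{j:\,|r_j^k|>t_k}R_{ij}^2\le\Lambda^2\sqrt{C_0}\,I .
\]
By Markov's inequality $\E I^2\le(2d_k/t_k)^{16}$. Moreover $I$ is a $2\Lambda/(t_k\sqrt N)$-Lipschitz function of the Gaussian vector. Hence $\|I\|_{L^8}\le Cd_k^4+C\Lambda(d_kN)^{-1/2}$. As $(Ry^{k+1})_i$ has mean zero, the Gaussian inequality yields
\[
[r^{k+1}]_{16}\le(1-c_0)d_k+C_\Lambda\big(d_k^2+(d_kN)^{-1/4}\big).
\]
Take $d$ so small that $C_\Lambda d\le c_0/4$ and $\sum_{k\ge k_0}t_k\le\delta$. While $d_k\ge N^{-1/6}$ we have $(d_kN)^{-1/4}\le N^{-1/24}d_k$, so for large $N$ the right side is at most $d_{k+1}$. At the first $k$ with $d_k<N^{-1/6}$ we get $\E\|r^k\|_\infty^{16}\le Nd_k^{16}\to0$. The right side of (\ref{telescope}) is then at most $C\delta$ w.h.p. \done

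This proves Theorem 2(b) for $\gamma>0$. For $\gamma=0$, take a Gaussian $w$ of small variance. By Brunn's theorem the volume at zero displacement is at least the geometric mean of the volumes at displacements $w$ and $-w$. The lower bound follows from the case $\gamma>0$ and the continuity of $\phi$. Theorem 2 is proved.

It remains to treat the matrices of Theorem 1. Their singular values lie w.h.p.\ in an interval $[c,C]$, so the Marchenko--Pastur law gives
\be
N^{-1}\ln\det\xi\xi^T\to\alpha\ln\sigma^2-\theta\ln\theta-\alpha .
\label{det}
\ee
By (\ref{dual}), displacing $\cF$ by at most $t\sqrt N/K$ gives a volume between $V(\omega_{-t})$ and $V(\omega_t)$. For Gaussian entries the law of $\cF$ is rotation invariant, and its squared distance from the origin has the law of $N|g|^2/(\sigma^2\chi^2_{n+1})=\rho^2M+o(N)$. The Haar version of (\ref{detsystem}) is also rotation invariant, with squared distance $\rho^2\chi_M^2$. The two spaces can thus be coupled to differ by a displacement $o(\sqrt N)$. By the continuity of $\phi$, the volume law holds for Gaussian entries.

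For other entries we use the smoothed volume of \cite{BM},
\[
\tilde V_\beta(\omega)=(\beta/\pi)^{M/2}\int_\Omega e^{-\beta\sum_\mu h_\mu^2}\,ds,\qquad h_\mu=\sum_i\xi_i^\mu s_i-g^\mu .
\]
It is the average of $\tilde V$ over a Gaussian perturbation of $g$ of variance $1/2\beta$. Every section of $\Omega$ lies in a ball of radius $L\sqrt N$, and so has volume at most $C^N$. Separating small and large perturbations, we find that for any $t,B>0$ and large $\beta$, w.h.p.
\be
\tfrac12\tilde V(\omega_{-t})\le\tilde V_\beta(\omega)\le\tilde V(\omega_t)+e^{-BN}.
\label{sandwich}
\ee

At fixed $\beta$ we replace the entries by Gaussians one at a time, following Lindeberg's method as in \cite{KM}. Let $\avg\cdot$ now be the Gibbs average for $\tilde V_\beta$, and $\avg\cdot_\mu$ the average with equation $\mu$ removed. The third derivative of $\ln\tilde V_\beta$ in $\xi_i^\mu$ is bounded by $C_\beta\avg{1+|h_\mu|^3}\le C_\beta\avg{1+|h_\mu|^3}_\mu$. The last inequality holds because the weight $e^{-\beta h_\mu^2}$ decreases with $|h_\mu|$. The average $\avg\cdot_\mu$ does not depend on row $\mu$. So the total change of $\E\ln\tilde V_\beta$ is at most $C_\beta N^{-1/2}\sum_\mu(1+|g^\mu|^3)=o(N)$. Adding equation $\mu$ lowers the logarithm of the integral by at most $\beta\avg{h_\mu^2}_\mu$. By the Efron--Stein inequality, the variance of $\ln\tilde V_\beta$ is then at most $C_\beta\sum_\mu(1+|g^\mu|^4)=o(N^2)$.

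Thus $N^{-1}\ln\tilde V_\beta$ is asymptotically the same in the two ensembles. Apply (\ref{det}) and (\ref{sandwich}) to both and let $B\to\infty$. This places $N^{-1}\ln V(\omega)$ asymptotically between $\phi(\omega_{-2t})$ and $\phi(\omega_{2t})$ for small $t$, and we let $t\to0$. The absence of solutions above $\alpha_c$ follows from (\ref{two}) as before. Theorem 1 is proved.

We can now compare with the replica calculation of \cite{BM}. For $g=0$ and $\omega=[-L/2,L/2]$, equations (\ref{central}) and (\ref{det}) give
\be
\tilde V=L^{N-M}\Big(\frac e{\alpha\sigma^2}\Big)^{M/2}e^{N\Delta(\alpha)+o(N)} .
\ee
The first two factors are the large $L$ result of \cite{BM}. The last factor does not depend on $L$ and is exponentially small, because $\Prob(|z|\le x)<\min(1,x\sqrt{2/\pi})$ forces $\Delta<0$. No fraction of free variables has to be introduced. We also see that the center of an asymmetric interval cannot be absorbed into an independent inhomogeneity. For $\omega=[0,L]$ and $\gamma=0$, equation (\ref{alphac}) gives the classical value $\alpha_c=1/2$ \cite{Wendel}. The centered interval with $\gamma=L/2$ has instead $\alpha_c<1/2$, since $(|z|-l)_+^2+l^2>z^2/2$ unless $|z|=2l$.

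There are many flat systems. For a prime $N\equiv1\pmod4$, the Paley equations $\sum_j\big(\frac{i-j}N\big)s_j=\sqrt Ns_i$, written with the Legendre symbol, have $\alpha=1/2$ and $P_{ij}=\delta_{ij}/2+O(N^{-1/2})$. For an orthogonal $M\times M$ matrix $O$, the system $s'=Os$ in $N=2M$ variables has
\[
P=\frac12\begin{pmatrix}1&O^T\\O&1\end{pmatrix}.
\]
It is flat if $|O_{ij}|\le C/\sqrt M$, as for the Hadamard and cosine transforms. It is incoherent whenever $\sum_{ij}O_{ij}^4=o(M)$. For the cube $Q=[-1/2,1/2]^M$ we have $V=2^{M/2}\,\mathrm{vol}(Q\cap OQ)$, so Theorem 2(a) shows that all such rotations give the same overlap:
\be
\mathrm{vol}(Q\cap OQ)^{1/M}\to\sqrt\pi\,\max_{x>0}\frac{\Prob(|z|\le x)^2}x\approx0.89 .
\ee

This example also shows why hypotheses of the above kind are needed. The identity $O=1$ gives a projector with constant diagonal but an overlap equal to one, so the off-diagonal condition in (\ref{incoh}) cannot be dropped. Next let $O$ be a direct sum of Hadamard blocks of size $k\to\infty$, with $k=o(\ln N)$. The sequence is incoherent. For $\gamma>0$, however, one equation of each block is impossible to satisfy with probability at least $e^{-Ck}$, independently from block to block. So w.h.p.\ there is no solution, however small $\gamma$ is, and incoherence alone does not suffice in Theorem 2(b).

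In conclusion, the flexibility of a dense linear system with bounded variables is given by the entropy (\ref{phi}), and it is lost at the threshold (\ref{alphac}). Both quantities are insensitive to the law of the coefficients, and they are shared by a large class of deterministic matrices. For central sections the volume is fixed by the single condition (\ref{incoh}), which can be checked on a given matrix and allows diluted systems whose connectivity grows arbitrarily slowly. Our results concern the leading exponential order and leave out the point $\alpha=\alpha_c$. They also leave open networks of bounded connectivity, such as metabolic ones, where the volume can depend on the local structure of the graph.

\begin{thebibliography}{99}
\bibitem{fba} J. S. Edwards and B. O. Palsson, PNAS {\bf 97}, 5528 (2000).
\bibitem{MG} D. Challet, M. Marsili and R. Zecchina, Phys. Rev. Lett. {\bf 84}, 1824 (2000).
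\bibitem{DF} M. E. Dyer and A. M. Frieze, SIAM J. Comput. {\bf 17}, 967 (1988).
\bibitem{Vaaler} J. D. Vaaler, Pacific J. Math. {\bf 83}, 543 (1979).
\bibitem{Ball} K. Ball, Lecture Notes in Math. {\bf 1376}, 251 (1989).
\bibitem{KL} A. Koldobsky and M. Lifshits, Lecture Notes in Math. {\bf 1745}, 119 (2000).
\bibitem{APS} R. Adamczak, P. Pivovarov and P. Simanjuntak, Ann. Probab. {\bf 52}, 93 (2024).
\bibitem{BM} G. Bianconi and R. Mulet, {\it On the flexibility of complex systems}, arXiv:cond-mat/0606237 (2006).
\bibitem{Wendel} J. G. Wendel, Math. Scand. {\bf 11}, 109 (1962); see also S. Landmann and A. Engel, arXiv:1904.06977 (2019).
\bibitem{TOH} C. Thrampoulidis, S. Oymak and B. Hassibi, Proc. Mach. Learn. Res. {\bf 40}, 1683 (2015), building on Y. Gordon, Israel J. Math. {\bf 50}, 265 (1985).
\bibitem{Gardner} E. Gardner, J. Phys. A {\bf 21}, 257 (1988).
\bibitem{ST} M. Shcherbina and B. Tirozzi, Commun. Math. Phys. {\bf 234}, 383 (2003).
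\bibitem{BCPS} J. Barbier, W.-K. Chen, D. Panchenko and M. S\'aenz, {\it Performance of Bayesian linear regression in a model with mismatch}, arXiv:2107.06936.
\bibitem{CCM} F. Camilli, P. Contucci and E. Mingione, arXiv:2612.04291 (2026).
\bibitem{MPR} E. Marinari, G. Parisi and F. Ritort, J. Phys. A {\bf 27}, 7647 (1994).
\bibitem{DLS} R. Dudeja, Y. M. Lu and S. Sen, Ann. Probab. {\bf 51}, 1616 (2023).
\bibitem{WZF} T. Wang, X. Zhong and Z. Fan, Ann. Appl. Probab. {\bf 34}, 3943 (2024).
\bibitem{GJKP} N. Gorini, C. Jones, D. Kunisky and L. Pesenti, arXiv:2604.11729 (2026).
\bibitem{DSL} R. Dudeja, S. Sen and Y. M. Lu, IEEE Trans. Inf. Theory {\bf 70}, 7923 (2024).
\bibitem{BP} {\it A projection criterion for Gaussian phase transitions in basis pursuit}, arXiv:2612.44452.
\bibitem{FMWW} Z. Fan, T. Misiakiewicz, L. Wang and G. G. Wen, arXiv:2607.10102 (2026).
\bibitem{MS} J. A. Mingo and R. Speicher, J. Funct. Anal. {\bf 262}, 2272 (2012).
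\bibitem{NWT} C. St. J. A. Nash-Williams, J. London Math. Soc. {\bf 36}, 445 (1961); W. T. Tutte, {\it ibid.} {\bf 36}, 221 (1961).
\bibitem{VAMP} S. Rangan, P. Schniter and A. K. Fletcher, IEEE Trans. Inf. Theory {\bf 65}, 6664 (2019); K. Takeuchi, {\it ibid.} {\bf 66}, 368 (2020).
\bibitem{DK} A. S. Dalalyan and A. Karagulyan, Stochastic Process. Appl. {\bf 129}, 5278 (2019).
\bibitem{RV} M. Rudelson and R. Vershynin, Commun. Pure Appl. Math. {\bf 62}, 1707 (2009).
\bibitem{LV} Yu. Lyubarskii and R. Vershynin, IEEE Trans. Inf. Theory {\bf 56}, 3491 (2010).
\bibitem{Pisier} G. Pisier, Lecture Notes in Math. {\bf 1206}, 167 (1986).
\bibitem{KM} S. B. Korada and A. Montanari, IEEE Trans. Inf. Theory {\bf 57}, 2440 (2011).
\end{thebibliography}
\end{document}
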